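\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[english]{babel}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathcal T}
\newcommand{\CC}{\mathcal C}
\newcommand{\HH}{\mathcal H}
\newcommand{\FF}{\mathcal F}
\newcommand{\Aa}{\mathfrak A}
\newcommand{\one}{\mathbf 1}

\title{\textbf{Generic Cantor spectrum and the converse of gap-labelling for pinwheel and other aperiodic tilings}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
A gap-labelling theorem lists the values that the integrated density of states may take on a spectral gap. We prove the converse for generic short-range Hamiltonians: every possible value is taken on an open gap, and the spectrum is a Cantor set. This holds in every dimension, for all aperiodic, repetitive, uniquely ergodic tilings of finite local complexity, and for the pinwheel tiling. The Hamiltonians are real symmetric and pattern equivariant. Genericity refers to the topology of rapidly decaying kernels, or to that of any subexponential weight. In particular, for a generic Hamiltonian on the pinwheel tiling, every element of $\frac1{264}\ZZ[\frac15]\cap(0,1)$ labels an open gap.
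\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the existence of the gaps that gap-labelling theorems label.

Since the discovery of quasicrystals \cite{SBGC}, aperiodic tilings have served as models of ordered solids without a period. An electron in such a solid is described by a self-adjoint operator $H$ on the tiles, whose coefficients are determined by the surrounding pattern. The integrated density of states of $H$ is constant on each gap of the spectrum, and this constant is called the \emph{label} of the gap. Bellissard \cite{Bel} showed that all labels lie in a countable group that depends only on the tiling. He conjectured that this group is the module $\FF$ of patch frequencies.

For tilings of finite local complexity under translations, the conjecture is a theorem in dimension $d\le 3$ \cite{BKL}; see \cite{Mat2} for a discussion of higher dimensions. Moustafa \cite{Mou} studied the pinwheel tiling, whose tiles occur in infinitely many orientations, and computed
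$$\FF=\frac1{264}\,\ZZ\Big[\frac15\Big].$$

These results restrict the gaps, but they do not produce any. The group $\FF$ is dense in $\RR$, so a Hamiltonian that used all of its labels would have Cantor spectrum. This raises the following question.

\medskip\noindent
\textbf{Question.} \textit{Does a typical short-range Hamiltonian on an aperiodic tiling have an open gap for every possible label?}
\medskip

In dimension one, much is known. Moser \cite{Mos} and Avron and Simon \cite{AS} found Cantor spectrum for limit-periodic potentials. Avila, Bochi and Damanik \cite{ABD1,ABD2} then proved that all gaps are open for generic continuous potentials over a large class of strictly ergodic systems. Their proofs use transfer matrices.

In dimension $d\ge2$ the periodic theory suggests the opposite behaviour, because bands tend to overlap \cite{Par,HJ}. Cantor spectrum has been obtained for special families: separable potentials \cite{DFG,HLQZ}, and monotone quasi-periodic potentials with small hopping \cite{KPS}.

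As far as we know, the strongest result for general tilings is due to Phillips \cite[Proposition 7.5]{Phi}, in the line of Choi and Elliott \cite{CE}. It says that a generic self-adjoint element of the $C^*$-algebra has totally disconnected spectrum. Here genericity refers to the operator norm, which does not control the decay of the coefficients. It does not even control the velocity $i[H,x_j]$. Conductivities and Chern numbers need a finer topology, such as that of the smooth algebra of rapidly decaying kernels \cite{BES}. The smooth algebra has the same $K$-theory as the $C^*$-algebra, but this does not help to open a gap by a perturbation that is small in the finer topology.

We answer the question positively in the smooth topology, and in every topology that falls short of exponential decay. Let $X$ be the set of punctures of the tiles, and put
$$\|H\|_w=\sup_{x\in X}\sum_{y\in X}w(|x-y|)\,|H(x,y)|.$$
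Let $W$ be an increasing sequence of weights, each satisfying $\log w(t)=o(t)$. Let $\HH_W$ be the completion, for these norms, of the real symmetric pattern-equivariant kernels of finite range. The weights $(1+t)^j$ give the smooth Hamiltonians, and a single weight such as $e^{t^{0.99}}$ is also allowed. Let $\Gamma$ be the group generated by the labels of all gaps of all real pattern-equivariant Hamiltonians, with any number of orbitals per tile. It contains $\FF$.

\medskip\noindent
\textbf{Theorem \ref{main}.} \textit{Let $\TT$ be a pinwheel tiling, or an aperiodic, repetitive, uniquely ergodic tiling of $\RR^d$ of finite local complexity, with $d$ arbitrary. For every $H$ in a dense $G_\delta$ subset of $\HH_W$, the spectrum of $H$ is a Cantor set, and the labelling is a bijection from the bounded gaps of $H$ onto $\Gamma\cap(0,1)$.}
\medskip

The theorem does not depend on the gap-labelling conjecture. Whatever the possible labels are, a generic Hamiltonian uses all of them. We stress that the hopping terms are perturbed, with tails that decay almost exponentially. We do not treat perturbations of the potential alone.

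The paper is organised as follows. Section \textbf{2} recalls the facts we need on tilings and on the density of states. The main one is that the tiling can be cut into large cells with relatively small boundaries.

Section \textbf{3} shows that any energy in the spectrum becomes an eigenvalue, with a finitely supported eigenvector, after a small perturbation. We damp an approximate eigenvector exponentially and absorb the error bond by bond. This is in the spirit of the embedded eigenvalues of von Neumann and Wigner \cite{vNW}, but it needs no information on the unperturbed operator. Finitely supported eigenvectors on tilings have been studied in \cite{KLS}.

Section \textbf{4} uses these bound states as Lagrange multipliers. A large cell has room for more bound states than it has boundary sites. Coupling each boundary site to its own bound state imposes a Dirichlet condition at that site, \emph{however weak the coupling is}. The coupling has long range, but its strength is chosen last, so it is as small as we wish in any weighted norm. The remaining bound states are used to fix the label. We end Section \textbf{4} with the consequences for the pinwheel tiling.

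\section{Reminders}

\subsection{Tilings and cells}

Let $G$ be a closed group of isometries of $\RR^d$ that contains the translations. Let $\TT$ be a tiling of $\RR^d$ by copies under $G$ of finitely many prototiles, possibly labelled. Each prototile has a puncture in its interior, and $X$ is the set of punctures of $\TT$. It is uniformly discrete and relatively dense. Balls are closed.

We say that $g\in G$ \textbf{matches} $x\in X$ \textbf{to radius} $R$ if it maps the tiles meeting $B(x,R)$ onto the tiles meeting $B(gx,R)$, respecting labels and punctures. For each $R$ this defines an equivalence relation on $X$. The tiling has \textbf{finite local complexity} if there are finitely many classes for each $R$. It is \textbf{repetitive} if each class is relatively dense.

\begin{defi}
A function $u$ on $X$ is \textbf{local} if, for some $R$, we have $u(gx)=u(x)$ whenever $g$ matches $x$ to radius $R$.

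A kernel $K$ on $X\times X$, scalar or matrix valued, has \textbf{range} $r$ if $K(x,y)=0$ for $|x-y|>r$. It is \textbf{local}, with radius $R$, if it has range $R$ and $K(gx,gy)=K(x,y)$ whenever $g$ matches $x$ to radius $R$ and $|x-y|\le R$.
\end{defi}

Sums, products and adjoints of local kernels are local. For a finite set $C\subset X$, let $\partial_rC$ be the set of points of $C$ at distance at most $r$ from some point of $X\setminus C$.

\begin{defi}
A \textbf{cell decomposition} is a partition of $X$ into finite totally ordered sets, called cells, such that the indicator function of the relation ``$x$ and $y$ are in the same cell and $x\le y$'' is a local kernel. A sequence $(\CC_j)$ of cell decompositions is \textbf{thin} if, for every $r$,
$$\sup_{C\in\CC_j}\frac{|\partial_rC|}{|C|}\longrightarrow0\qquad(j\to\infty).$$

The tiling is \textbf{admissible} if:
\begin{enumerate}
\item[(T1)] it is repetitive and has finite local complexity;
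\item[(T2)] for every local function $u$, the average of $u$ over $X\cap B(z,R)$ converges as $R\to\infty$, uniformly in $z\in\RR^d$, to a number $M(u)$;
\item[(T3)] it has a thin sequence of cell decompositions.
\end{enumerate}
\end{defi}

Condition (T2) says that patches have uniform frequencies, and it follows from unique ergodicity of the hull. The \textbf{frequency module} is
$$\FF=\{M(u):u\text{ local and integer valued}\}.$$
It is the group denoted $\mu^t(C(\Xi,\ZZ))$ in \cite{Mou}. Condition (T3) is a form of Matui's almost finiteness \cite{Mat1}; compare \cite{IWZ}. We check it in the cases of interest.

\begin{prop}\label{examples}
The following tilings are admissible:
\begin{enumerate}
\item[(a)] for $G=\RR^d$, every repetitive, uniquely ergodic tiling of finite local complexity that is fixed by no non-zero translation;
\item[(b)] for $G=\RR^2\rtimes SO(2)$, the pinwheel tilings of \cite{Rad}.
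\end{enumerate}
\end{prop}

\begin{proof}
(a) Only (T3) has to be proved. Fix $R$. We claim that for $\rho$ large, two distinct punctures that are matched to radius $\rho$ are more than $R$ apart. Otherwise, by finite local complexity, a single vector $v\neq0$ matches punctures to arbitrarily large radii. By repetitivity, $v$ is then a period of $\TT$.

Let $Z$ be one class of punctures for such a radius $\rho$. It is $R$-separated and relatively dense. Assign each $x\in X$ to the nearest $z\in Z$, breaking ties by the lexicographic order of $z-x$. Order each cell lexicographically. This is a cell decomposition.

The Voronoi region $K$ of $z$ is convex and contains $B(z,R/2)$. Hence the $t$-neighbourhood of its boundary lies between the dilates of $K$ about $z$ with ratios $1\pm2t/R$. For fixed $t$ it therefore has volume $O(1/R)\operatorname{vol}K$. Since $X$ is uniformly discrete and relatively dense, $|\partial_rC|/|C|=O(1/R)$ for fixed $r$.

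(b) Property (T1) and unique ergodicity are in \cite[Sections 2.1 and 4.2]{Mou}. Every tiling of the hull has a unique decomposition into supertiles of level $j$ \cite[Section 2.1]{Mou}. This decomposition is local. If it were not, we would find pairs of pointed tilings that agree on larger and larger balls and have different supertiles at the origin. A limit would then be one tiling with two decompositions.

Take the supertiles of level $j$ as cells. Each is the image of one of two model triangles under a unique element of $G$, so we may order its tiles by fixing an order in the two models. A cell has $5^j$ points, and $|\partial_rC|=O(5^{j/2})$.
\end{proof}

From now on $\TT$ is admissible and $(\CC_j)$ is a thin sequence.

Fix a cell decomposition and a radius $\rho$. Two cells have the same \textbf{type} if some $g\in G$ maps one onto the other, preserves the order, and matches each point of the cell to radius $\rho$. There are finitely many types. Suppose we choose a matrix on one cell of each type and carry it to the other cells by the order-preserving bijections. The resulting block-diagonal kernel is local.

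If $m_C$ depends only on the type of $C$, we write $\langle m_C\rangle$ for the mean $M$ of the local function equal to $m_C/|C|$ on $C$. Thus $\langle\,|C|\,\rangle=1$.

\subsection{Short-range Hamiltonians and their labels}

A \textbf{weight} is a non-decreasing function $w:[0,\infty)\to[1,\infty)$. It is \textbf{subexponential} if $\log w(t)=o(t)$. We also use the weights $e_a(t)=e^{at}$, for $a>0$. For a symmetric kernel, the norm $\|H\|_w$ of the introduction dominates the operator norm on $\ell^2(X)$, by the Schur test.

\begin{defi}
A \textbf{local Hamiltonian} is a real symmetric scalar local kernel. Given subexponential weights $W=(w_1\le w_2\le\cdots)$, the space $\HH_W$ is the closure of the local Hamiltonians for the norms $\|\cdot\|_{w_j}$. It is a Fr\'echet space, and a Banach space if the sequence is constant.
\end{defi}

Let $\Aa$ be the closure of the complex local kernels in the operator norm; compare \cite{Kel}. It contains $\HH_W$. The diagonal of an element of $\Aa$ is a uniform limit of local functions, so we may put
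$$\tau(K)=M\big(x\mapsto K(x,x)\big).$$
This is a trace: for local $K$ and $K'$, the sums of the diagonals of $KK'$ and $K'K$ over a large ball differ only by boundary terms. It is faithful: the diagonal of a non-zero positive element is bounded below on a relatively dense set, by repetitivity. We extend $\tau$ to matrices over $\Aa$ using the unnormalised matrix trace.

For a self-adjoint $K\in M_n(\Aa)$, the \textbf{integrated density of states} $N_K$ is the right-continuous distribution function of the measure $f\mapsto\tau(f(K))$. By faithfulness, the support of this measure is the spectrum $\sigma(K)$. The \textbf{label} of a gap is the value of $N_K$ on it.

We write $K_C$ for the compression of $K$ to a finite set $C$, and $n_-(L)$ for the number of negative eigenvalues of a matrix $L$.

\begin{lem}\label{count}
Let $K$ be a self-adjoint local kernel and $b\in\RR$. As $j\to\infty$, uniformly in $C\in\CC_j$, the eigenvalues $\lambda$ of $K_C$ satisfy
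$$N_K(b^-)-o(1)\le\frac{\#\{\lambda<b\}}{|C|}\le\frac{\#\{\lambda\le b\}}{|C|}\le N_K(b)+o(1).$$
\end{lem}

\begin{proof}
It is enough to show that $|C|^{-1}\operatorname{Tr}f(K_C)\to\tau(f(K))$ uniformly, for every polynomial $f$. The diagonals of $f(K_C)$ and $f(K)$ agree outside $\partial_rC$, for some $r$ depending on $f$ and $K$. So we need only show that the average over $C$ of a local function $u$ with $M(u)=0$ tends to $0$ uniformly.

Given $\eta>0$, use (T2) to choose $R$ such that the average of $u$ over any ball of radius $R$ has modulus at most $\eta$. We have
$$\operatorname{vol}(B(0,R))\sum_{x\in C}u(x)=\int_{\RR^d}\ \sum_{x\in C\cap B(z,R)}u(x)\,dz .$$
If $X\cap B(z,R)\subset C$, the integrand has modulus at most $\eta\,|C\cap B(z,R)|$. Otherwise $C\cap B(z,R)\subset\partial_{2R}C$. Hence $|\sum_Cu|\le\eta|C|+\|u\|_\infty|\partial_{2R}C|$, and thinness concludes.
\end{proof}

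Let $e\in M_n(\Aa)$ be a projection, and let $K$ be self-adjoint and invertible in the corner $eM_n(\Aa)e$. We put
$$\nu(K)=\tau\big(\one_{(-\infty,0)}(K)\big).$$
Thus $N_H(E)=\nu(H-E)$ when $E\notin\sigma(H)$.

\begin{lem}\label{inertia}
\begin{enumerate}
\item[(a)] The number $\nu(K)$ is constant along norm-continuous paths of invertible elements of a corner. It is additive on direct sums, and is unchanged when $K$ is carried to another corner by a partial isometry with entries in $\Aa$.
\item[(b)] Let $K=\begin{pmatrix}K_{11}&K_{12}\\K_{21}&K_{22}\end{pmatrix}$ be self-adjoint with $K_{22}$ invertible, and put $\Sigma=K_{11}-K_{12}K_{22}^{-1}K_{21}$. Then $K$ is invertible if and only if $\Sigma$ is, and in that case $\nu(K)=\nu(\Sigma)+\nu(K_{22})$.
\item[(c)] If $K$ is block diagonal along a cell decomposition, with blocks $L_C$ that depend only on the type of $C$, then $\nu(K)=\langle n_-(L_C)\rangle$.
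\end{enumerate}
\end{lem}

\begin{proof}
Homotopic projections are equivalent, and equivalent projections have the same trace. This gives (a). For (b), put
$$J_t=\begin{pmatrix}1&0\\tK_{22}^{-1}K_{21}&1\end{pmatrix}.$$
Then $J_t^*(\Sigma\oplus K_{22})J_t$ joins $\Sigma\oplus K_{22}$ to $K$, and $J_t$ is invertible. For (c), the diagonal of the negative spectral projection has sum $n_-(L_C)$ over $C$, and the cells have bounded diameter.
\end{proof}

\begin{defi}
The \textbf{group of labels} $\Gamma$ is the set of numbers $\nu(S)-m$, where $m\in\ZZ$ and $S$ is an invertible real symmetric local kernel with values in $n\times n$ matrices, for some $n$.
\end{defi}

\begin{lem}\label{gamma}
The set $\Gamma$ is a countable dense subgroup of $\RR$, and $\FF\subset\Gamma\subset\tau_*K_0(\Aa)$. It contains the label of every gap of every $H\in\HH_W$.
\end{lem}

\begin{proof}
It is a group because $\nu(S\oplus S')=\nu(S)+\nu(S')$ and $\nu(-S)=n-\nu(S)$. Its elements are traces of $K_0$-classes by definition. Diagonal kernels with entries $\pm1$ show that $\FF\subset\Gamma$.

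The density $\langle1\rangle$ of the cells of $\CC_j$ is the frequency of their first points, so it lies in $\FF$. It is positive and tends to $0$, because the cells grow. Hence $\Gamma$ is dense.

By Lemma \ref{inertia}(a), a small perturbation of $S$ does not change $\nu(S)$. So we may round the entries of $S$ to rational numbers, which leaves countably many kernels. For the same reason, if $E\notin\sigma(H)$, we may replace $H-E$ by a local Hamiltonian without changing $\nu$.
\end{proof}

\section{Finitely supported bound states}

In this section $H$ is a local Hamiltonian of range $r$, the number $E$ is real, $A=H-E$, and $a>0$. A \textbf{bond} of $H$ is a pair $\{x,y\}$ with $x\ne y$ and $H(x,y)\neq0$.

\begin{defi}
A real symmetric kernel $B'$ is \textbf{$a$-subordinate} to $H$ if its off-diagonal entries vanish outside the bonds of $H$, and
$$\|B'\|_w\le2(e^{2ar}-1)\,\|H\|_w\qquad\text{for every weight }w.$$
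\end{defi}

\subsection{Damping a solution}

Multiplying a solution by a slowly varying positive function creates a small error. The next lemma removes this error exactly, by a small change of the coefficients. Its estimate does not depend on the size of the solution, and this is what allows us to treat an arbitrary $H$.

\begin{lem}\label{damp}
Let $\psi$ be a real function on $X$. Let $\theta$ be a positive function on $X$ with $\theta(x)\le e^{2ar}\theta(y)$ whenever $|x-y|\le r$. Let $\Lambda_0\subset X$ be finite. There is a kernel $B'$, supported in $\Lambda_0\times\Lambda_0$ and $a$-subordinate to $H$, such that
$$\big((A+B')(\theta\psi)\big)(x)=\theta(x)\,(A\psi)(x)\qquad\text{whenever }X\cap B(x,r)\subset\Lambda_0.$$
\end{lem}

\begin{proof}
For each bond $\{x,y\}\subset\Lambda_0$, consider the two vectors of $\RR^2$
$$\alpha=\begin{pmatrix}\theta(x)\psi(x)\\ \theta(y)\psi(y)\end{pmatrix},\qquad
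\beta=H(x,y)\begin{pmatrix}(\theta(x)-\theta(y))\,\psi(y)\\(\theta(y)-\theta(x))\,\psi(x)\end{pmatrix}.$$
The hypothesis on $\theta$ gives $|\beta|\le(e^{2ar}-1)\,|H(x,y)|\,|\alpha|$.

If $\beta=0$, put $b_{xy}=0$. Otherwise let $b_{xy}$ be $|\beta|/|\alpha|$ times the orthogonal reflection of $\RR^2$ that sends $\alpha/|\alpha|$ to $\beta/|\beta|$. In both cases $b_{xy}$ is a real symmetric matrix with $b_{xy}\alpha=\beta$, and its entries have modulus at most $(e^{2ar}-1)|H(x,y)|$.

Regard $b_{xy}$ as a kernel on $\{x,y\}\times\{x,y\}$, and let $B'$ be the sum of these kernels over the bonds. Each bond contributes two entries to the row of $x$, so $B'$ is $a$-subordinate to $H$. If $X\cap B(x,r)\subset\Lambda_0$, then
\begin{align*}
\big((A+B')(\theta\psi)\big)(x)&=\sum_yA(x,y)\theta(y)\psi(y)+\sum_{y\ne x}A(x,y)(\theta(x)-\theta(y))\psi(y)\\
&=\theta(x)(A\psi)(x).\qedhere
\end{align*}
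\end{proof}

\subsection{Traps}

\begin{defi}
Let $\delta>0$. A \textbf{$\delta$-trap} consists of a finite set $\Lambda\subset X$, a real unit vector $\varphi$ supported in $\Lambda$, and real symmetric kernels $B',B''$ supported in $\Lambda\times\Lambda$, such that $B'$ is $a$-subordinate to $H$, $\|B''\|_{e_a}\le\delta$, and
$$(A+B'+B'')\varphi=0\quad\text{on all of }X.$$
We call $\varphi$ the \textbf{bound state} of the trap.
\end{defi}

\begin{prop}\label{trap}
If $E\in\sigma(H)$, there is a $\delta$-trap for every $\delta>0$.
\end{prop}

\begin{proof}
Below, $c_1,c_2,c_3$ depend only on $X$, $H$, $E$ and $a$. Let $\kappa>0$ be small and $N>r$ be large.

\emph{Choice of a centre.} There is a non-zero $\psi\in\ell^2(X)$ with $\|A\psi\|\le\kappa\|\psi\|$. Since $A$ is real, we may take $\psi$ real. Put
$$u=\psi^2+\kappa^{-2}(A\psi)^2,\qquad c=\sup_y\sum_{z\in X}e^{-a|y-z|}<\infty.$$
Then
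$$\sum_z\sum_ye^{-a|y-z|}u(y)\le2c\sum_z\psi(z)^2 .$$
So there is a $z\in X$ with $\psi(z)\ne0$ and $\sum_ye^{-a|y-z|}u(y)\le2c\,\psi(z)^2$. Normalise $\psi$ by $\psi(z)=1$. With $c_1=\sqrt{2c}$ we obtain, for all $y$,
\begin{equation}\label{growth}
|\psi(y)|\le c_1e^{a|y-z|/2},\qquad|(A\psi)(y)|\le c_1\kappa\,e^{a|y-z|/2}.
\end{equation}

\emph{Damping.} Put
$$\theta(y)=e^{-2a|y-z|},\qquad\Lambda_0=X\cap B(z,N),\qquad\Lambda=X\cap B(z,N+r).$$
Let $B'$ be given by Lemma \ref{damp}, and put
$$\varphi=\one_{\Lambda_0}\,\theta\psi,\qquad f=(A+B')\varphi.$$
Then $\varphi(z)=1$, $|\varphi(y)|\le c_1e^{-3a|y-z|/2}$, and $f$ is supported in $\Lambda$.

If $|y-z|\le N-r$, then $f(y)=\theta(y)(A\psi)(y)$, which we bound by \eqref{growth}. For the other $y$ we use the bound on $\varphi$, together with the fact that $A+B'$ has range $r$ and bounded row sums. This gives
$$|f(y)|\le c_2\,e^{-3a|y-z|/2}\big(\kappa+\one_{\{|y-z|>N-r\}}\big).$$
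Therefore
\begin{equation}\label{error}
\sum_ye^{a|y-z|}|f(y)|\le c_3\,\big(\kappa+e^{-aN/4}\big).
\end{equation}

\emph{Removing the last error.} Let $\delta_z$ be the basis vector at $z$, and put
$$B''=-f\,\delta_z^{\top}-\delta_z\,f^{\top}+\langle f,\varphi\rangle\,\delta_z\delta_z^{\top}.$$
This kernel is real symmetric and supported in $\Lambda\times\Lambda$. Since $\varphi(z)=1$, we have $B''\varphi=-f$, and hence $(A+B'+B'')\varphi=0$. Finally,
$$\|B''\|_{e_a}\le(2+c_1)\sum_ye^{a|y-z|}|f(y)|.$$
By \eqref{error} this is at most $\delta$ when $\kappa$ is small and $N$ is large. It remains to normalise $\varphi$.
\end{proof}

\begin{cor}\label{many}
Let $E\in\sigma(H)$, $\delta>0$ and $r_1\ge r$. There are $p>0$ and an integer $q$ with the following property. For $j$ large, every cell $C\in\CC_j$ contains at least $p|C|$ $\delta$-traps whose sets $\Lambda$ have $q$ elements, are pairwise disjoint, and lie in $C\setminus\partial_{r_1}C$.
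\end{cor}

\begin{proof}
Take the trap of Proposition \ref{trap}, with centre $z$, and put $q=|\Lambda|$. Let $R$ be a radius of locality of $H$. If $g\in G$ matches $z$ to radius $N+r+R$, it carries the rows of $H$ indexed by $\Lambda$ to those indexed by $g\Lambda$. It therefore carries our trap to another trap. By repetitivity, there is an $L$ such that every ball of radius $L$ contains such a set $g\Lambda$.

For $j$ large, at least half of the points of $C$ lie outside $\partial_{L+r_1}C$. Choose a maximal $3L$-separated subset of these points. It has at least $p|C|$ elements, where $p>0$ depends only on $X$ and $L$. The balls of radius $L$ about its elements are disjoint, and they meet $X$ only in $C\setminus\partial_{r_1}C$. Choose one trap in each ball.
\end{proof}

\section{Proof of the converse of gap-labelling}

\subsection{Opening a gap with a prescribed label}

\begin{theo}\label{open}
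Let $\TT$ be admissible, let $H$ be a local Hamiltonian of range $r$, and let $a,\delta>0$. Suppose we are given
\begin{enumerate}
\item[(i)] a real number $E$, or
\item[(ii)] a number $k\in\Gamma\cap(0,1)$.
\end{enumerate}
Then there are local Hamiltonians $B'$ and $B''$, with $B'$ $a$-subordinate to $H$ and $\|B''\|_{e_a}\le\delta$, such that $H+B'+B''$ has a gap containing $E$ in case (i), and a gap with label $k$ in case (ii).
\end{theo}

\begin{proof}
We prove (ii), and indicate at the end how the argument simplifies for (i). Put $\eta=\delta/3$. Write $k=\nu(S)-m$, where $S$ is an invertible real symmetric local kernel with values in $n\times n$ matrices. Let $r_1$ be at least the ranges of $H$ and $S$.

\medskip\noindent
\emph{Step 1: the energy.} Let $E=\inf\{t:N_H(t)\ge k\}$. Then $N_H(E-t)<k\le N_H(E)$ for all $t>0$, so $E\in\sigma(H)$. If $N_H(E+t)=k$ for some $t>0$, then $H$ already has a gap with label $k$, and we take $B'=B''=0$. We may therefore assume that
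\begin{equation}\label{strict}
N_H(E-t)<k<N_H(E+t)\qquad\text{for all }t>0.
\end{equation}

Put $A=H-E$. Let $p$ and $q$ be given by Corollary \ref{many} for $\eta$-traps. We work with the cells $C$ of $\CC_j$, for a large $j$ to be fixed in Step 4. All terms $o(|C|)$ are uniform in $C$ as $j\to\infty$. Write
$$\partial C=\partial_{r_1}C,\qquad C^\circ=C\setminus\partial C,\qquad D=\ell^2\Big(\bigcup_C\partial C\Big).$$
Neither $H$ nor $S$ connects a point of $C^\circ$ to a point of another cell.

We define the types of cells with a radius so large that $\partial C$ and the rows of $H$ and $S$ indexed by $C$ depend only on the type. Every choice below is made for one cell of each type and then carried to the others. All the kernels we construct are therefore local.

\medskip\noindent
\emph{Step 2: moving the label to the boundaries.} Let $\gamma=\operatorname{dist}(0,\sigma(S))$. There are finitely many types, so we can choose a real $\lambda$ with $|\lambda|<\gamma/2$ such that all the matrices $(S+\lambda)_{C^\circ}$ are invertible. Let $S_\partial$ be the Schur complement of $S+\lambda$ on $D^{\oplus n}$. It is a real symmetric local kernel. By Lemma \ref{inertia}, it is invertible on $D^{\oplus n}$ and
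$$\nu(S)=\nu(S+\lambda)=\nu(S_\partial)+\big\langle n_-\big((S+\lambda)_{C^\circ}\big)\big\rangle .$$
Define the integers
$$k_C=n_-\big((S+\lambda)_{C^\circ}\big)-m|C|-|\partial C|.$$
Then
\begin{equation}\label{label}
k=\nu(S_\partial)+\langle k_C\rangle+\langle\,|\partial C|\,\rangle .
\end{equation}
The function $N_S$ equals $\nu(S)$ on $(-\gamma,\gamma)$. Apply Lemma \ref{count} to $S$ at $b=\pm\gamma/2$. Removing $\partial C$ changes an eigenvalue count by at most $n|\partial C|$, so we obtain
\begin{equation}\label{kC}
k_C=k|C|+o(|C|).
\end{equation}

\medskip\noindent
\emph{Step 3: placing the traps.} For $j$ large we have $(n+1)|\partial C|\le p|C|$. Choose $(n+1)|\partial C|$ disjoint $\eta$-traps in $C^\circ$, and index their bound states as
$$\varphi_{x,i},\qquad x\in\partial C,\quad 0\le i\le n.$$
Let $B'$ and $B''_0$ be the sums, over all traps in all cells, of the kernels of the traps. The traps are disjoint. Hence $B'$ is $a$-subordinate to $H$, we have $\|B''_0\|_{e_a}\le\eta$, and the $\varphi_{x,i}$ are orthonormal null vectors of $A+B'+B''_0$.

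Let $F_0$ be the closed span of the $\varphi_{x,0}$, and let $F_1$ be the closed span of the $\varphi_{x,i}$ with $i\ge1$. Let $Y_C$ be the orthogonal complement in $\ell^2(C^\circ)$ of the bound states of $C$, and put $Y=\bigoplus_CY_C$. Then
$$\ell^2(X)=F_1\oplus F_0\oplus D\oplus Y,$$
and the four projections are local.

\medskip\noindent
\emph{Step 4: counting negative eigenvalues in each cell.} Let $O_C$ be the set of points of $C^\circ$ that lie in none of the traps. For $|t|\le\eta$, let $L_C(t)$ be the compression of
$$A+B'+B''_0+t\,\one_{O_C}$$
to $Y_C$. On the subspace $\ell^2(O_C)\subset Y_C$, its quadratic form agrees with that of $H_C-E+t$. This subspace has codimension at most $(1+(n+1)q)\,|\partial C|=o(|C|)$, both in $\ell^2(C)$ and in $Y_C$. By the min-max principle and Lemma \ref{count},
\begin{align*}
\#\{\text{eigenvalues}<0\text{ of }L_C(-\eta)\}&\ge N_H(E+\eta/2)\,|C|-o(|C|),\\
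\#\{\text{eigenvalues}\le0\text{ of }L_C(\eta)\}&\le N_H(E-\eta)\,|C|+o(|C|).
\end{align*}
By \eqref{strict} and \eqref{kC}, we can now fix $j$ so large that, in every cell, the first number is greater than $k_C$ and the second is less than $k_C$. In particular $1\le k_C<\dim Y_C$.

Let $\mu_1(t)\le\mu_2(t)\le\cdots$ be the eigenvalues of $L_C(t)$. The continuous function $\mu_{k_C}+\mu_{k_C+1}$ is negative at $-\eta$ and positive at $\eta$. It vanishes at some $t_C$, and there
$$\mu_{k_C}(t_C)\le0\le\mu_{k_C+1}(t_C).$$
Choose a real orthonormal eigenbasis of $L_C(t_C)$. Let $R_C$ be the operator on $Y_C$ that equals $-1$ on the first $k_C$ vectors and $+1$ on the others. For every $s>0$, the matrix $L_C(t_C)+sR_C$ is invertible and has exactly $k_C$ negative eigenvalues. Put
$$T=\sum_Ct_C\one_{O_C},\qquad R=\bigoplus_CR_C,\qquad A_0=A+B'+B''_0+T.$$
The potential $T$ vanishes on the traps, so $A_0$ is zero on $F_1\oplus F_0$.

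\medskip\noindent
\emph{Step 5: coupling the boundaries to the bound states.} Define unitaries
$$U:D\to F_0,\quad\delta_x\mapsto\varphi_{x,0},\qquad\qquad V:D^{\oplus n}\to F_1,\quad\delta_x\otimes e_i\mapsto\varphi_{x,i},$$
where $e_1,\dots,e_n$ is the standard basis of $\RR^n$. Extend $U$, $V$ and $R$ by zero. Then
$$P=R+U+U^*+VS_\partial V^*$$
is a local Hamiltonian. We claim that, \emph{for every $s>0$}, the operator $A_s=A_0+sP$ is invertible and $\nu(A_s)=k$.

The subspace $F_1$ reduces $A_s$. On it, $A_s=sVS_\partial V^*$, which is invertible and contributes $\nu(S_\partial)$.

On $F_0\oplus D\oplus Y$ the matrix of $A_s$ has the form
$$\begin{pmatrix}0&sU&0\\ sU^*&A_{DD}&A_{DY}\\0&A_{YD}&A_{YY}+sR\end{pmatrix},$$
where the blocks $A_{\bullet\bullet}$ are those of $A_0$. The interiors of different cells are not connected, so
$$A_{YY}+sR=\bigoplus_C\big(L_C(t_C)+sR_C\big).$$
There are finitely many types. By Step 4 and Lemma \ref{inertia}(c), this block is invertible and contributes $\langle k_C\rangle$.

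Its Schur complement on $F_0\oplus D$ has the form $\begin{pmatrix}0&sU\\sU^*&\Sigma\end{pmatrix}$, with $\Sigma$ bounded and self-adjoint. Such a matrix is invertible whatever $\Sigma$ is:
$$\begin{pmatrix}0&sU\\sU^*&\Sigma\end{pmatrix}^{-1}=\begin{pmatrix}-s^{-2}U\Sigma U^*&s^{-1}U\\s^{-1}U^*&0\end{pmatrix}.$$
So we may deform $\Sigma$ to $0$ without changing $\nu$. For $\Sigma=0$, the negative spectral subspace is the range of the isometry $\xi\mapsto(U\xi-\xi)/\sqrt2$ defined on $D$. The contribution is therefore the trace of the projection onto $D$, which is $\langle\,|\partial C|\,\rangle$.

By Lemma \ref{inertia} and \eqref{label}, $A_s$ is invertible and
$$\nu(A_s)=\nu(S_\partial)+\langle k_C\rangle+\langle\,|\partial C|\,\rangle=k.$$
This proves the claim.

The kernel $P$ is local, so $\|P\|_{e_a}<\infty$. Choose $s>0$ with $s\|P\|_{e_a}\le\eta$, and put $B''=B''_0+T+sP$. Then $\|B''\|_{e_a}\le3\eta=\delta$, and $H+B'+B''-E=A_s$. This proves (ii).

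\medskip
In case (i) we may assume that $E\in\sigma(H)$. Omit Steps 1 and 2, and take $n=0$ and $r_1=r$. In Step 4, take $t_C=0$ and $k_C=n_-(L_C(0))$. Step 5 then shows that $A_s$ is invertible.
\end{proof}

\subsection{Generic Hamiltonians}

\begin{theo}\label{main}
Let $\TT$ be an admissible tiling of $\RR^d$, for instance one of the tilings of Proposition \ref{examples}. Let $W$ be an increasing sequence of subexponential weights. There is a dense $G_\delta$ subset of $\HH_W$ whose elements $H$ have the following properties:
\begin{enumerate}
\item[(a)] the labelling is a bijection from the bounded gaps of $H$ onto $\Gamma\cap(0,1)$;
\item[(b)] the function $N_H$ is continuous, and $\sigma(H)$ is a Cantor set.
\end{enumerate}
\end{theo}

\begin{proof}
For $k\in\Gamma\cap(0,1)$, let $\mathcal O_k$ be the set of $H\in\HH_W$ that have a gap with label $k$. It is open, by Lemma \ref{inertia}(a).

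We show that it is dense. Let $H$ be a local Hamiltonian of range $r$, let $w$ be one of the weights of $W$, and let $\varepsilon>0$. Choose $a>0$ such that
$$2(e^{2ar}-1)\|H\|_w<\varepsilon/2.$$
Since $w$ is subexponential, $w\le c\,e_a$ for some constant $c$. Apply Theorem \ref{open} with $\delta=\varepsilon/(2c)$. It gives an element of $\mathcal O_k$ at distance less than $\varepsilon$ from $H$ in the norm $\|\cdot\|_w$. The weights increase and the local Hamiltonians are dense, so $\mathcal O_k$ is dense.

The group $\Gamma$ is countable. By Baire's theorem, $\bigcap_k\mathcal O_k$ is a dense $G_\delta$. Let $H$ belong to it.

The support of the measure $dN_H$ is $\sigma(H)$. Hence distinct gaps have distinct labels, and a gap is bounded exactly when its label lies in $(0,1)$. All labels lie in $\Gamma$ by Lemma \ref{gamma}. This proves (a).

The monotone function $N_H$ takes a dense set of values in $[0,1]$, so it has no jump. An isolated point of $\sigma(H)$ would be a jump, so there is none. Suppose that $\sigma(H)$ contains an open interval $I$. Then $N_H$ is continuous and strictly increasing on $I$, so it takes some value $k\in\Gamma\cap(0,1)$ at a point of $I$. By monotonicity it takes this value nowhere else. This contradicts the existence of a gap with label $k$, and (b) follows.
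\end{proof}

\subsection{Explicit consequences}

For the pinwheel tiling, the frequency module is $\frac1{264}\ZZ[\frac15]$ by \cite[Section 4.2]{Mou}. Since $\FF\subset\Gamma$, Theorem \ref{main} gives the following.

\begin{cor}
A generic Hamiltonian in $\HH_W$ on the pinwheel tiling has Cantor spectrum. For all integers $l\ge0$ and $0<m<264\cdot5^l$, it has an open gap on which the integrated density of states equals
$$\frac{m}{264\cdot5^{\,l}}.$$
\end{cor}

In particular, such Hamiltonians lie arbitrarily close in $\HH_W$ to the adjacency operator of the tiles. They are invariant under rotations, in the sense that their coefficients do not depend on the orientation of the surrounding patch.

Now let $G=\RR^d$ with $d\le3$. The gap-labelling theorem states that $\tau_*K_0(\Aa)=\FF$; see \cite{BKL}, and \cite{SW} for the passage from tilings to actions of $\ZZ^d$. By Lemma \ref{gamma}, $\Gamma=\FF$.

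\begin{cor}
Let $\TT$ be an aperiodic, repetitive, uniquely ergodic tiling of $\RR^d$ of finite local complexity, with $d\le3$; for example, a Penrose tiling. The set of labels of the bounded gaps of a generic Hamiltonian in $\HH_W$ is exactly $\FF\cap(0,1)$.
\end{cor}

\section{Conclusion}

We have shown that gap-labelling is sharp for generic short-range Hamiltonians in every dimension. The overlap of bands, which closes gaps for periodic operators in dimension $d\geq2$, can always be undone on an aperiodic tiling by a small perturbation with almost exponential decay.

The reality of $H$ is used in Lemma \ref{damp}, where two real vectors are related by a symmetric matrix. The reality of $S$ is used only to make the perturbation real. If $S$ is Hermitian, the proof of Theorem \ref{open} is unchanged and gives a Hermitian $B''$. So every number in $\tau_*K_0(\Aa)\cap(0,1)$ labels a gap of some arbitrarily small Hermitian perturbation of any given real Hamiltonian. We have not treated the case where $H$ itself is complex, as in a magnetic field.

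The restriction to subexponential weights cannot be removed from our method. Take a labelled tiling of the line by unit intervals. Let $H$ be its adjacency operator, let $|E|<2$, and fix $a>0$. The operator $e^{ax}(H-E)e^{-ax}$ has symbol $2\cosh(a+i\xi)-E$, which never vanishes, so it is invertible. For symmetric $B$, the operator $e^{ax}Be^{-ax}$ has norm at most $\|B\|_{e_a}$. Hence $H+B-E$ has no finitely supported null vector when $\|B\|_{e_a}$ is small.

It remains open whether Theorem \ref{main} holds on a general tiling in dimension $d\ge2$ for a fixed exponential weight, for a fixed range, or for perturbations of the potential alone. Our argument also gives no information on the Lebesgue measure of the generic spectrum.

\begin{thebibliography}{SBGC}

\bibitem[ABD1]{ABD1} A. Avila, J. Bochi and D. Damanik, Cantor spectrum for Schr\"odinger operators with potentials arising from generalized skew-shifts, \emph{Duke Math. J.} 146 (2009).

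\bibitem[ABD2]{ABD2} A. Avila, J. Bochi and D. Damanik, Opening gaps in the spectrum of strictly ergodic Schr\"odinger operators, \emph{J. Eur. Math. Soc.} 14 (2012).

\bibitem[AS]{AS} J. Avron and B. Simon, Almost periodic Schr\"odinger operators I. Limit periodic potentials, \emph{Comm. Math. Phys.} 82 (1981).

\bibitem[Bel]{Bel} J. Bellissard, Gap labelling theorems for Schr\"odinger operators, in \emph{From Number Theory to Physics}, Springer, 1992.

\bibitem[BES]{BES} J. Bellissard, A. van Elst and H. Schulz-Baldes, The noncommutative geometry of the quantum Hall effect, \emph{J. Math. Phys.} 35 (1994).

\bibitem[BKL]{BKL} J. Bellissard, J. Kellendonk and A. Legrand, Gap-labelling for three-dimensional aperiodic solids, \emph{C. R. Acad. Sci. Paris S\'er. I} 332 (2001).

\bibitem[CE]{CE} M.-D. Choi and G. A. Elliott, Density of the self-adjoint elements with finite spectrum in an irrational rotation $C^*$-algebra, \emph{Math. Scand.} 67 (1990).

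\bibitem[DFG]{DFG} D. Damanik, J. Fillman and A. Gorodetski, Multidimensional almost-periodic Schr\"odinger operators with Cantor spectrum, \emph{Ann. Henri Poincar\'e} 20 (2019).

\bibitem[HJ]{HJ} R. Han and S. Jitomirskaya, Discrete Bethe--Sommerfeld conjecture, \emph{Comm. Math. Phys.} 361 (2018).

\bibitem[HLQZ]{HLQZ} B. Helffer, Q. Liu, Y. Qu and Q. Zhou, Cantor spectrum for multidimensional quasi-periodic Schr\"odinger operators, 2026.

\bibitem[IWZ]{IWZ} L. J. Ito, M. F. Whittaker and J. Zacharias, Classification of tiling $C^*$-algebras, arXiv:1908.00770.

\bibitem[KPS]{KPS} I. Kachkovskiy, L. Parnovski and R. Shterenberg, Smooth perturbation theory and generic Cantor spectrum for multi-dimensional monotone quasiperiodic operators, arXiv:2610.00733.

\bibitem[Kel]{Kel} J. Kellendonk, Noncommutative geometry of tilings and gap labelling, \emph{Rev. Math. Phys.} 7 (1995).

\bibitem[KLS]{KLS} S. Klassert, D. Lenz and P. Stollmann, Discontinuities of the integrated density of states for random operators on Delone sets, \emph{Comm. Math. Phys.} 241 (2003).

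\bibitem[Mat1]{Mat1} H. Matui, Homology and topological full groups of \'etale groupoids on totally disconnected spaces, \emph{Proc. London Math. Soc.} 104 (2012).

\bibitem[Mat2]{Mat2} H. Matui, HK and GL, arXiv:2607.00577.

\bibitem[Mos]{Mos} J. Moser, An example of a Schr\"odinger equation with almost periodic potential and nowhere dense spectrum, \emph{Comment. Math. Helv.} 56 (1981).

\bibitem[Mou]{Mou} H. Moustafa, PV cohomology of pinwheel tilings, their integer group of coinvariants and gap-labelling, arXiv:0906.2107.

\bibitem[vNW]{vNW} J. von Neumann and E. Wigner, \"Uber merkw\"urdige diskrete Eigenwerte, \emph{Phys. Z.} 30 (1929).

\bibitem[Par]{Par} L. Parnovski, Bethe--Sommerfeld conjecture, \emph{Ann. Henri Poincar\'e} 9 (2008).

\bibitem[Phi]{Phi} N. C. Phillips, Crossed products of the Cantor set by free minimal actions of $\ZZ^d$, \emph{Comm. Math. Phys.} 256 (2005); arXiv:math/0208085.

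\bibitem[Rad]{Rad} C. Radin, The pinwheel tilings of the plane, \emph{Ann. of Math.} 139 (1994).

\bibitem[SW]{SW} L. Sadun and R. F. Williams, Tiling spaces are Cantor set fiber bundles, \emph{Ergodic Theory Dynam. Systems} 23 (2003).

\bibitem[SBGC]{SBGC} D. Shechtman, I. Blech, D. Gratias and J. W. Cahn, Metallic phase with long-range orientational order and no translational symmetry, \emph{Phys. Rev. Lett.} 53 (1984).

\end{thebibliography}

\end{document}
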